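\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}
\title{The Schwarzian law at the spectral edge for the Sachdev--Ye--Kitaev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the edge of the spectrum of the Sachdev--Ye--Kitaev Hamiltonian with $N$ fermions and $p$-body interactions. The Schwarzian theory predicts that the eigenvalue density there is proportional to $\sinh(2\pi\sqrt{x})$. We prove this prediction, almost surely and with explicit constants, whenever $(N\log N)^{1/3}\ll p\ll N^{1/2}$. In the same range we prove the predicted formulas for the partition function and for the spectral two-point function. The proof computes moments of order $N^2/p^4$ up to a factor $1+o(1)$, by comparing them with the random Dyck paths of a tridiagonal matrix. Smaller values of $p$, including fixed $p$, remain open.
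\end{abstract}

\section{Introduction and Summary}

The aim of this paper is to prove a local law at the spectral edge of the Sachdev--Ye--Kitaev (SYK) model \cite{SY,K}. Physicists describe this edge by the Schwarzian theory \cite{MS,C+,SW}, and this description is the basis of the relation between the model and two-dimensional gravity. To our knowledge, it has been derived rigorously from the Hamiltonian only in an iterated limit, which we recall in section \ref{sec:model}.

\begin{defn}
Let $N$ and $p$ be even. Let $\psi_1,\dots,\psi_N$ be Hermitian matrices of size $2^{N/2}$ with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. For $I=\{i_1<\dots<i_r\}$ put $\Psi_I=\mathrm{i}^{r(r-1)/2}\psi_{i_1}\cdots\psi_{i_r}$. The SYK Hamiltonian is
\[
H=\binom Np^{-1/2}\sum_{|I|=p}J_I\Psi_I,
\]
where the $J_I$ are independent standard Gaussian variables.
\end{defn}

We write $\tr=2^{-N/2}\Tr$. Throughout the paper $p=p(N)$ satisfies
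\begin{equation}\label{eq:range}
\lambda:=\frac{2p^2}{N}\to0,\qquad \eta:=\frac{\log N}{p\lambda}=\frac{N\log N}{2p^3}\to0 .
\end{equation}
The global eigenvalue distribution is then Gaussian \cite{FTW}. The edges lie far out in its tails, near $\pm2/\sqrt\lambda$ \cite{BKM}. To zoom in on the lower edge, set
\[
\kappa=2-\frac{\pi^2}{6},\qquad
E_N=\frac{2}{\sqrt{1-e^{-\lambda}}}\Big(1-\frac\kappa p\Big),\qquad
a_N=\sqrt{\frac2\pi}\,\lambda^{3/2}e^{-\pi^2/(2\lambda)} .
\]
Let $e_i$ be the eigenvalues of $H$ and $v_i$ corresponding orthonormal eigenvectors. Define $x_i$ and $\mu_N$ by
\[
e_i=-E_N\Big(1-\frac{\lambda^2x_i}{2}\Big),\qquad
\mu_N=\frac{1}{2^{N/2}a_N}\sum_i\delta_{x_i}.
\]
The limiting measure and its Laplace transform are
\[
d\mu(x)=\mathbf 1_{x>0}\sinh(2\pi\sqrt x)\,dx,\qquad
\cL(t)=\int e^{-tx}d\mu(x)=\Big(\frac\pi t\Big)^{3/2}e^{\pi^2/t}.
\]
For $\Delta>0$ we also put
\[
W_\Delta(x,y)=\frac{\big|\Gamma\big(\Delta+\mathrm i(\sqrt x+\sqrt y)\big)\,\Gamma\big(\Delta+\mathrm i(\sqrt x-\sqrt y)\big)\big|^2}{2\pi^2\,\Gamma(2\Delta)},
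\]
\[
\cL_\Delta(t_1,t_2)=\iint e^{-t_1x-t_2y}\,W_\Delta(x,y)\,d\mu(x)\,d\mu(y).
\]

\begin{thm}\label{thm:main}
Assume \eqref{eq:range}. The following statements hold with probability $1$ as $N\to\infty$, for any coupling of the matrices $H$.

\emph{(a)} $\mu_N((-\infty,x])\to\mu((-\infty,x])$ for every $x\in\mathbb R$.

\emph{(b)} For every $t>0$, at the inverse temperature $\beta=2t/(\lambda^2E_N)$,
\[
\Tr e^{-\beta H}=(1+o(1))\,2^{N/2}a_N\,e^{\beta E_N}\Big(\frac\pi t\Big)^{3/2}e^{\pi^2/t}.
\]

\emph{(c)} Let $K=K_N\subset\{1,\dots,N\}$ be a given deterministic sequence with $\Delta_N:=|K|/p\to\Delta\in(0,\infty)$. Then, vaguely on $\mathbb R^2$,
\[
\frac{1}{2^{N/2}a_N\lambda^{2\Delta_N}}\sum_{i,j}|\langle v_i,\Psi_Kv_j\rangle|^2\,\delta_{(x_i,x_j)}
\longrightarrow W_\Delta(x,y)\,d\mu(x)\,d\mu(y).
\]
\end{thm}

\begin{rmk}
The limits in (a) and (b) are the Schwarzian density of states and partition function \cite{C+,GV,SW}. The limit in (c) is the Schwarzian two-point function in the energy basis \cite{BAK,MTV}. The window under study has relative width $\lambda^2$, and it contains only a fraction $\exp(-(1+o(1))\pi^2N/(4p^2))$ of the spectrum. The constant $\kappa$ agrees with the formal expansion of the ground state energy in powers of $1/p$ \cite{T}.
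\end{rmk}

Theorem \ref{thm:main} is deduced from the following asymptotics for high moments.

\begin{thm}\label{thm:mom}
Assume \eqref{eq:range}. If $k\lambda^2\to t\in(0,\infty)$, then
\[
\mathbb E\tr H^{2k}=(2+o(1))\,a_NE_N^{2k}\,\cL(t).
\]
Suppose in addition that $2k=m+m'$, with $m\lambda^2/2\to t_1>0$ and $m'\lambda^2/2\to t_2>0$. Then, for $K$ as above,
\[
\mathbb E\tr\big(H^m\Psi_KH^{m'}\Psi_K\big)=(2+o(1))\,a_NE_N^{2k}\,\lambda^{2\Delta_N}\cL_\Delta(t_1,t_2).
\]
The corresponding expectations of odd total degree in $H$ are zero.
\end{thm}

Our strategy is the one Wong \cite{W} used for Gaussian $\beta$-ensembles, following the work of Sinai and Soshnikov \cite{SS} on Wigner matrices. He writes a high moment as the corner entry of a power of a tridiagonal matrix and regards the resulting Dyck paths as random. Height and local time estimates then show that paths of exceptional weight are too rare to matter. For SYK the tridiagonal matrix is only an approximation, and its moments can be wrong by an unbounded factor. We show that the logarithm of the error is essentially a count of triangles. This count is concentrated so sharply that its only effect is to move the edge.

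Section \ref{sec:model} describes the tridiagonal model and earlier work. Theorem \ref{thm:mom} is proved in section \ref{sec:proof}, and theorem \ref{thm:main} is derived from it in the appendix. The following notion of smallness will be convenient.

\begin{defn}
A sequence of real random variables $X_N$ is \emph{negligible} if $\bE e^{s|X_N|}\to1$ for every $s>0$.
\end{defn}

Finite sums and constant multiples of negligible sequences are negligible. So is any sequence dominated in absolute value by a negligible one. If $X_N$ is negligible, then $e^{X_N}\to1$ in $L^2$. To prove negligibility it suffices to show that $\limsup\bE e^{sX_N}\le1$ for every real $s$. Indeed, this gives $\bE\cosh(sX_N)\to1$, and hence both convergence in probability and uniform integrability.

\section{Chord diagrams and the tridiagonal model}\label{sec:model}

A chord diagram $\sigma$ is a pairing of $\{1,\dots,2k\}$. Its crossing graph $G_\sigma$ has the chords as vertices, and two chords are adjacent if their endpoints alternate. We write $\cro(\sigma)$ for the number of edges of $G_\sigma$, $T(\sigma)$ for the number of triangles, and $d_c$ for the degree of the chord $c$.

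We have $\Psi_I^2=1$, and $\Psi_I\Psi_K=(-1)^{|I\cap K|}\Psi_K\Psi_I$ when $|I|$ is even. Wick's formula therefore gives
\begin{equation}\label{eq:wick}
\mathbb E\tr H^{2k}=\sum_\sigma w(G_\sigma),\qquad
w(G)=\mathbb E\prod_{\{b,c\}\text{ edge of }G}(-1)^{|I_b\cap I_c|},
\end{equation}
where the $I_c$ are independent uniform $p$-subsets of $\{1,\dots,N\}$. The weight $w(G_\sigma)$ will be compared with $q^{\cro(\sigma)}$, where $q=e^{-\lambda}$. Let
\[
Q_k=\sum_\sigma q^{\cro(\sigma)},\qquad \bP(\sigma)=q^{\cro(\sigma)}/Q_k,
\]
and let $\bE$ denote expectation under $\bP$.

There is a classical encoding of diagrams by Dyck paths, see \cite{ISV}. Read the points from left to right. Put a chord on top of a stack at its left endpoint, and remove it at its right endpoint. The sizes $h_0,\dots,h_{2k}$ of the stack form a Dyck path $h$. Let $n_i$ be the height just before the $i$-th down step. The \emph{mark} $\xi_i\in\{0,\dots,n_i-1\}$ is the number of chords lying above the chord removed at that step. We also write $\xi_c$ for the mark of the chord $c$. The map $\sigma\mapsto(h,\xi)$ is a bijection, and $\cro(\sigma)=\sum_i\xi_i$.

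Let $\zeta$ be geometric, with $\bP(\zeta\ge j)=q^j$ for $j\ge0$, and let $\zeta_n=\zeta\bmod n$. Then $\zeta_n\le\zeta$, and $\bP(\zeta_n=j)$ is proportional to $q^j$ for $0\le j<n$. Let $\ell_n=\#\{i:n_i=n\}$ be the local time of the path at level $n$. The encoding yields two facts.

1) Given $h$, the marks are independent, and $\xi_i$ has the law of $\zeta_{n_i}$.

2) The probability of $h$ is proportional to $Y(h)=\prod_{n\ge1}(1-q^n)^{\ell_n}$, and $Q_k=(1-q)^{-k}\sum_hY(h)$.

\noindent In particular $Q_k=(A^{2k})_{00}$, where
\[
A=\frac1{\sqrt{1-q}}\begin{pmatrix}
0&\sqrt{1-q}&&\\
\sqrt{1-q}&0&\sqrt{1-q^2}&\\
&\sqrt{1-q^2}&0&\ddots\\
&&\ddots&\ddots
\end{pmatrix}.
\]
This matrix is diagonalized by the continuous $q$-Hermite polynomials, see \cite{ISV} and \cite[Section 13.1]{I}. Write $(u;q)_\infty=\prod_{j\ge0}(1-uq^j)$ and $\hat E=2/\sqrt{1-q}$.

\begin{thm}[$q$-Hermite orthogonality and the $q$-Mehler formula]\label{thm:qH}
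The spectral measure of $A$ at the index $0$ is the law of $\hat E\cos\theta$, where $\theta\in[0,\pi]$ has density
\[
f(\theta)=\frac2\pi\sin\theta\sum_{n\ge0}(-1)^nq^{n(n+1)/2}\sin((2n+1)\theta).
\]
For $0<r<1$, its orthonormal polynomials $P_n$ satisfy
\[
\sum_{n\ge0}r^nP_n(\hat E\cos\theta)P_n(\hat E\cos\phi)=M_r(\theta,\phi):=
\frac{(r^2;q)_\infty}{\big|(re^{\mathrm i(\theta+\phi)};q)_\infty(re^{\mathrm i(\theta-\phi)};q)_\infty\big|^2}.
\]
\end{thm}

The behaviour of these formulas at the edge is known from \cite{C+,GV,BINT}. We include a proof of the version we need.

\begin{lem}\label{lem:q}
For $k,m,m'$ as in theorem \ref{thm:mom} and $\alpha_N\to\alpha\in(0,\infty)$,
\[
Q_k=(2+o(1))\,a_N\hat E^{2k}\cL(t),\qquad
\bE q^{\alpha_Nh_m}=(1+o(1))\,\lambda^{2\alpha_N}\frac{\cL_\alpha(t_1,t_2)}{\cL(t)} .
\]
\end{lem}

\begin{proof}
Poisson summation gives
\[
f(\theta)=\sqrt{\frac8{\pi\lambda}}\;e^{\lambda/8-2\theta^2/\lambda}\sin\theta
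\sum_{j\ge0}(-1)^je^{-(2j+1)^2\pi^2/(2\lambda)}\sinh\frac{2\pi(2j+1)\theta}{\lambda}.
\]
For $0<\theta\le\pi/2$, the $j$-th term is at most $(2j+1)e^{-2\pi^2j^2/\lambda}$ times the term $j=0$ in absolute value. Substitute $\theta=\lambda\sqrt x$ on this interval. Then $a_N^{-1}f(\theta)\,d\theta$ has a density in $x$ which converges to $\sinh(2\pi\sqrt x)$ and is bounded by a constant times this function. Also $\cos^{2k}\theta\to e^{-tx}$ and $\cos^{2k}\theta\le e^{-k\lambda^2x}$. Dominated convergence and the symmetry $\theta\mapsto\pi-\theta$ give the first claim.

For the second claim, splitting the path at time $m$ gives
\[
Q_k\bE r^{h_m}=\sum_n r^n(A^m)_{0n}(A^{m'})_{n0}
=\hat E^{2k}\iint\cos^m\theta\cos^{m'}\!\phi\;M_r(\theta,\phi)f(\theta)f(\phi)\,d\theta\,d\phi .
\]
Take $r=q^{\alpha_N}$. We use the standard formulas
\[
(q^u;q)_\infty=\frac{(q;q)_\infty(1-q)^{1-u}}{\Gamma_q(u)},\qquad
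(q;q)_\infty^3\sim\Big(\frac{2\pi}{\lambda}\Big)^{3/2}e^{-\pi^2/(2\lambda)}=\frac{2\pi^2a_N}{\lambda^3},
\]
where $\Gamma_q\to\Gamma$ locally uniformly on $\operatorname{Re}u>0$. They show that
\[
a_N\lambda^{-2\alpha_N}M_r(\lambda\sqrt x,\lambda\sqrt y)\to W_\alpha(x,y).
\]
Since $0\le M_r(\theta,\phi)\le M_r(0,0)$, dominated convergence applies again. The squares $[0,\pi/2]^2$ and $[\pi/2,\pi]^2$ contribute equally, because $m+m'$ is even. The other two squares contribute nothing in the limit: for fixed $x,y$ and large $N$ we have $M_r(\lambda\sqrt x,\pi-\lambda\sqrt y)\le1$, while $a_N\lambda^{-2\alpha_N}\to0$.
\end{proof}

We now turn to what is known about $H$ itself. When $\lambda$ tends to a positive constant, each fixed moment of $H$ converges to the corresponding moment of $A$. This was proved by Erd\H os and Schr\"oder \cite{ES} for quantum spin glasses and by Feng, Tian and Wei \cite{FTW} for SYK. One therefore obtains the density $\mu$ by letting $N\to\infty$ first and $\lambda\to0$ afterwards. This is the triple scaling argument of \cite{C+}. Fixed moments give no information on the edge when $p=N^\alpha$ with $\alpha<1/2$.

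Several recent papers go further. The limiting free energy was found at high temperature by Gamarnik, Pernice, Schmidhuber and Zlokapa \cite{GPSZ}. He \cite{He} determined the free energy and the spectral edge to leading order, using moments of order $N/p^2$ in part of the argument. Benigni and Cipolloni \cite{BC} proved a local law and eigenvector delocalization. In our range of $p$ the closest result is the following one \cite{BKM}. We use it only for part (b) of theorem \ref{thm:main}.

\begin{thm}[Basu, Kothari, Midha]\label{thm:BKM}
If $p^2/N<1/16$, then
\[
\frac{\sqrt{2N}}p\Big(1-O\big(p^{-1/2}+p^4/N^2\big)\Big)\le\mathbb E\|H\|\le\frac{\sqrt{2N}}p+O(1).
\]
Moreover, $\mathbb P\big(\big|\|H\|-\mathbb E\|H\|\big|\ge s\big)\le2e^{-cNs^2}$ for all $s\geq 0$ and a constant $c>0$.
\end{thm}

The gap between these two bounds is much wider than the window in theorem \ref{thm:main}. Resolving that window takes moments of order $(N/p^2)^2$, and it takes the moments themselves, not only their logarithms. The Schwarzian path integral has been constructed rigorously in \cite{BLW}, as an object in its own right.

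Finally, Garc\'ia-Garc\'ia, Jia and Verbaarschot \cite{GJV} showed that for a fixed diagram the first correction to the $q$-Hermite weight is proportional to its number of triangles. They asked why the $q$-Hermite approximation is so accurate, and pointed out that its success at low temperature is unexpected. Lemma \ref{lem:weight} extends their expansion to large diagrams. Corollary \ref{cor:QH} answers the question at the edge in the range \eqref{eq:range}.

\section{Combinatorial considerations}\label{sec:proof}

In this section $k\lambda^2\to t\in(0,\infty)$ and $N$ is large. Constants may depend on $t$ and $\Delta$. By \eqref{eq:range},
\begin{equation}\label{eq:small}
\frac\lambda p\le\eta\lambda^2,\qquad \frac1{p^2}\le\eta\lambda^2,\qquad
\frac{k\lambda}{p}+\frac k{p^2}+\frac{pk}N=O(\eta).
\end{equation}
Three things could spoil the comparison of $w(G_\sigma)$ with $q^{\cro(\sigma)}$. Some chords may have too many crossings. The Dyck path may stay too long near the bottom, where the marks are strongly truncated. The number of triangles may fluctuate too much. We first expand the weight, and then treat these three possibilities in turn.

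The expansion uses the polymer method for the Potts model in the form given by Sokal \cite{So}, with an induction due to Dobrushin. We need two facts from \cite[Section 4]{So}. The first is Penrose's inequality. If the edge weights of a finite graph satisfy $|1+v_e|\le1$, then
\[
\Big|\sum_{F\text{ connected spanning}}\ \prod_{e\in F}v_e\Big|\le\sum_{F\text{ spanning tree}}\ \prod_{e\in F}|v_e| .
\]
The second is that, in a graph with degrees at most $d$, a given vertex lies in at most $(ed)^j$ subtrees with $j$ edges.

\begin{lem}\label{lem:weight}
Let $G$ be a graph with $n$ vertices and degrees $d_c$. Define $w(G)$ as in \eqref{eq:wick}, but with $I_c$ of size $p_c$, where $1\le p_c\le P$. If $66Pn\le N$, then $w(G)>0$ and
\begin{align*}
\log w(G)={}&-\frac2N\sum_{\text{edges}}p_bp_c-\frac8{N^2}\sum_{\text{triangles}}p_bp_cp_{c'}\\
&+O\Big(\frac{P^3}{N^2}\sum_cd_c+\frac{P^4}{N^3}\sum_c(1+d_c)^3\Big),
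\end{align*}
with an absolute implied constant.
\end{lem}

\begin{proof}
Replace each vertex $c$ by $p_c$ slots. Join two slots by an edge of weight $v_e=-1$ if they belong to the same vertex, and by an edge of weight $v_e=-2$ if they belong to adjacent vertices. For a set $V$ of slots let
\[
Z_V(z)=\sum_Fz^{\operatorname{rk}F}\prod_{e\in F}v_e .
\]
Here $F$ runs over all sets of edges inside $V$, and $\operatorname{rk}F$ is $|V|$ minus the number of components of $(V,F)$. Write $Z$ when $V$ consists of all the slots, and $Z^0$ for the same polynomial after the edges of $G$ have been deleted.

Give the slots independent uniform colours in $\{1,\dots,N\}$. Expanding the product shows that
\[
Z(1/N)=\mathbb E\prod_e\big(1+v_e\mathbf 1\{\text{the ends of $e$ have the same colour}\}\big).
\]
The factors with $v_e=-1$ force the colours within each vertex to be distinct. The other factors produce the signs in \eqref{eq:wick}. Hence $w(G)=Z(1/N)/Z^0(1/N)$.

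Suppose that all degrees inside $V$ are at most $d$, and that $|z|\le1/(33d)$. We claim that $Z_V\ne0$ and
\begin{equation}\label{eq:ratio}
|Z_V/Z_{V\setminus x}-1|\le\tfrac12\qquad(x\in V).
\end{equation}
We argue by induction on $|V|$. Decomposing according to the component $V'$ of $x$ gives
\[
Z_V=Z_{V\setminus x}+\sum_{V'\ni x,\ |V'|\ge2}z^{|V'|-1}C(V')\,Z_{V\setminus V'},
\]
where $C(V')$ is the sum of $\prod v_e$ over the connected spanning edge sets of $V'$. Let $j=|V'|-1$. By Penrose's inequality, $|C(V')|$ is at most $2^j$ times the number of spanning trees of $V'$. By induction, $|Z_{V\setminus V'}|\le2^j|Z_{V\setminus x}|$. So the left side of \eqref{eq:ratio} is at most $\sum_{j\ge1}(4e/33)^j<\frac12$, which proves the claim.

Now order the vertices of $G$ by increasing degree, and insert their slots one at a time. When a slot of $c$ is inserted, all degrees among the slots present are at most $P(1+d_c)$. By \eqref{eq:ratio}, the increment of $\log Z$ is analytic and bounded by $1$ on the disc of radius
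\[
R_c=\frac1{33P(1+d_c)}\ge\frac2N .
\]
The increment is real for real $z$, so $w(G)>0$. By Cauchy's estimate, its value at $z=1/N$ differs from its quadratic Taylor polynomial by at most $2(NR_c)^{-3}$. Summing over the slots, for both $Z$ and $Z^0$, gives the second error term.

It remains to find the quadratic Taylor polynomial. The edge sets of rank one are single edges. Those of rank two are pairs of edges and triangles. Therefore
\[
\log Z=z\sum_ev_e+z^2\Big(-\frac12\sum_ev_e^2+\sum_{\text{triangles}}v_ev_{e'}v_{e''}\Big)+O(z^3).
\]
Terms involving only one vertex of $G$ cancel against $\log Z^0$. Terms involving exactly two adjacent vertices $b,c$ contribute $-2p_bp_cz+O(P^3)z^2$. A triangle $b,c,c'$ of $G$ contributes $-8p_bp_cp_{c'}z^2$.
\end{proof}

Put
\[
\gamma=\frac{8p^3}{N^2}=\frac{2\lambda^2}p,\qquad S(\sigma)=\eta\lambda^2\sum_c(1+\lambda d_c)^3 .
\]
By \eqref{eq:small}, lemma \ref{lem:weight} applies to \emph{every} diagram with $k$ chords, and it gives
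\begin{equation}\label{eq:expand}
w(G_\sigma)=q^{\cro(\sigma)}\exp\big(-\gamma T(\sigma)+O(S(\sigma))\big).
\end{equation}
We first show that chords with many crossings do no harm.

\begin{prop}\label{prop:deg}
$S$ is negligible under $\bP$.
\end{prop}

\begin{proof}
The mark $\xi_c$ counts the chords which cross $c$ and end after it. Hence $d_c=\xi_c+\xi'_c$, where $\xi'_c$ counts the chords which cross $c$ and end before it. Reversing the order of the $2k$ points preserves $\bP$ and exchanges $\xi$ with $\xi'$. So it is enough to treat $\eta\lambda^2\sum_i(1+\lambda\xi_i)^3$.

Fix $s>0$. Since $\xi_i\le k$ and $\lambda(1+\lambda k)$ is bounded, for large $N$ we have
\[
s\eta\lambda^2(1+\lambda\xi_i)^3\le\tfrac12(1+\lambda\xi_i).
\]
Using $e^x\le1+xe^x$ and $\zeta_n\le\zeta$, we obtain
\[
\bE\big[e^{s\eta\lambda^2(1+\lambda\xi_i)^3}\,\big|\,h\big]
\le1+s\eta\lambda^2\,\bE\big[(1+\lambda\zeta)^3e^{(1+\lambda\zeta)/2}\big]\le1+Cs\eta\lambda^2 .
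\]
The marks are independent given $h$. The exponential moment of the sum is therefore at most $\exp(Cs\eta\lambda^2k)$, which tends to $1$.
\end{proof}

Next we bound the local time that the path accumulates near the bottom.

\begin{prop}\label{prop:loc}
The variable $\frac{\log N}p\sum_{n\ge1}\ell_nq^n$ is negligible under $\bP$.
\end{prop}

\begin{proof}
Fix $s>0$ and let $\delta=s(\log N)/p$, which is less than $1$ for large $N$. Since $q^n\le-\log(1-q^n)$, we have $\exp(\delta\sum_n\ell_nq^n)\le Y^{-\delta}$. Let $\langle\cdot\rangle$ denote the uniform average over Dyck paths of length $2k$. By Jensen's inequality,
\[
\bE Y^{-\delta}=\frac{\langle Y^{1-\delta}\rangle}{\langle Y\rangle}\le\langle Y\rangle^{-\delta}.
\]
There are at most $4^k$ Dyck paths, so lemma \ref{lem:q} gives $\langle Y\rangle\ge Q_k\hat E^{-2k}\ge e^{-C/\lambda}$. Thus $\bE Y^{-\delta}\le e^{C\delta/\lambda}=e^{Cs\eta}\to1$.
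\end{proof}

We come to the triangles. The term $\gamma T$ is of order $k/p$, which can be a power of $N$. We need to know it up to an additive error $o(1)$.

\begin{prop}\label{prop:tri}
One can write
\[
\gamma T=\frac{2\kappa k}p+X+X',
\]
where $X$ is negligible, $X'\ge0$, and $\bP(X'\neq0)\to0$.
\end{prop}

\begin{proof}
For a chord $b$, let $B_b$ be the set of chords above $b$ at the moment $b$ is removed. Thus $|B_b|=\xi_b$. For $c\in B_b$, let $r(b,c)$ be the number of members of $B_b$ above $c$ at the moment $c$ is removed. Three chords $b,c,c'$, listed in their order of removal, form a triangle exactly when $c,c'\in B_b$ and $c'$ lies above $c$. Hence
\[
T=\sum_b\sum_{c\in B_b}r(b,c).
\]
Let $D=(\log N)/\lambda$, and let $T_D$ be the same sum with $r$ replaced by $\min(r,D)$. Set $X'=\gamma(T-T_D)\ge0$. Since $r(b,c)\le\xi_c$, we have $\bP(X'\ne0)\le kq^D=k/N\to0$.

Define
\[
\rho(j)=\bE\min(\zeta_j,D),\qquad g(j)=\sum_{i=1}^j\rho(i),\qquad
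\tau_n=\bE g(\zeta_n),\qquad\tau=\bE g(\zeta).
\]
Note that $0\le\rho(j)\le\bE\zeta\le1/\lambda$. Let $j(b,c)$ be the number of members of $B_b$ still in the stack just before $c$ is removed. As $c$ runs over $B_b$, this number takes each of the values $1,\dots,\xi_b$ once. Writing $c_i$ for the $i$-th chord removed, we obtain
\begin{equation}\label{eq:decomp}
T_D=k\tau+\sum_iV_i+\sum_i\big(g(\xi_i)-\tau_{n_i}\big)-\sum_n\ell_n(\tau-\tau_n),
\end{equation}
where
\[
V_i=\sum_{b:\,c_i\in B_b}\Big(\min\big(r(b,c_i),D\big)-\rho\big(j(b,c_i)\big)\Big).
\]
We show that each of the three sums in \eqref{eq:decomp}, multiplied by $\gamma$, is negligible. We then compute $\tau$.

\emph{The first sum.} Condition on $h$ and on $\xi_1,\dots,\xi_{i-1}$. For each chord $b$ already removed, the surviving members of $B_b$ occupy consecutive places in the stack, because new chords arrive only on top. Suppose there are $j\geq1$ of them. Given that $c_i$ lies in this block, its depth within the block has the law of $\zeta_j$. (This is the familiar restriction property of Mallows permutations, see \cite{BP}.) So the contribution of each $b$ to $V_i$ has conditional mean zero, and the $V_i$ are martingale differences.

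The sum defining $V_i$ has $\xi'_{c_i}\le d_{c_i}\le k$ terms, and $\gamma D=2\eta\lambda^2$. Hence
\[
\gamma|V_i|\le2\eta\lambda^2d_{c_i}\le C\eta,\qquad \gamma^2\sum_iV_i^2\le4\eta S .
\]
Fix $s\in\mathbb R$. The inequality $e^{x-x^2}\le1+x$ for $|x|\le\frac12$ shows that, for large $N$,
\[
\bE\exp\Big(2s\gamma\sum_iV_i-4s^2\gamma^2\sum_iV_i^2\Big)\le\bE\prod_i(1+2s\gamma V_i)=1 .
\]
By the Cauchy--Schwarz inequality and proposition \ref{prop:deg},
\[
\bE e^{s\gamma\sum_iV_i}\le\big(\bE e^{16s^2\eta S}\big)^{1/2}\to1 .
\]

\emph{The second sum.} Given $h$, its terms are independent and centered, and
\[
\gamma|g(\xi_i)-\tau_{n_i}|\le\frac2p(1+\lambda\xi_i).
\]
The inequality $e^x\le1+x+x^2e^{|x|}$ bounds the exponential moment of order $s$ by $(1+Cs^2/p^2)^k$ for large $N$. This tends to $1$ by \eqref{eq:small}.

\emph{The third sum.} The function $g$ is nondecreasing with increments at most $1/\lambda$. Also $\bE(\zeta-\zeta_n)=nq^n/(1-q^n)$. With $y=\lambda n$ this gives
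\[
0\le\lambda^2(\tau-\tau_n)\le\frac y{e^y-1}\le(1+y)e^{-y}\le(1+\log N)\Big(q^n+\frac1N\Big).
\]
For the last step, treat $y\le\log N$ and $y>\log N$ separately. Consequently
\[
0\le\gamma\sum_n\ell_n(\tau-\tau_n)\le\frac{2(1+\log N)}p\Big(\sum_n\ell_nq^n+\frac kN\Big),
\]
which is negligible by proposition \ref{prop:loc}.

\emph{The constant.} We have $\tau=\sum_{j\ge1}q^j\rho(j)$. Since $\bE(\zeta-D)_+\le C/(\lambda N)$,
\[
\lambda\rho(j)=\frac\lambda{e^\lambda-1}-\frac{\lambda j}{e^{\lambda j}-1}+O(1/N).
\]
Comparing the sum with the integral of a function of bounded variation, we find
\[
\lambda^2\tau=\int_0^\infty e^{-y}\Big(1-\frac y{e^y-1}\Big)dy+O(\lambda)
=1-\sum_{n\ge2}\frac1{n^2}+O(\lambda)=\kappa+O(\lambda).
\]
So $\gamma k\tau=2\kappa k/p+O(k\lambda/p)$, and the error tends to zero by \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:mom}]
Expectations of odd degree vanish because $H$ and $-H$ have the same law. By \eqref{eq:expand} and propositions \ref{prop:deg} and \ref{prop:tri},
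\[
w(G_\sigma)=q^{\cro(\sigma)}e^{-2\kappa k/p}\big(1+\varepsilon(\sigma)\big),\qquad\bE\varepsilon^2\to0 .
\]
Here we used that $e^{-X'}$ is at most $1$ and tends to $1$ in probability. Summing over $\sigma$ gives
\begin{equation}\label{eq:compare}
\mathbb E\tr H^{2k}=(1+o(1))\,e^{-2\kappa k/p}\,Q_k .
\end{equation}
Since $k/p^2\to0$, we have $e^{-2\kappa k/p}\hat E^{2k}\sim E_N^{2k}$. The first claim now follows from lemma \ref{lem:q}.

For the mixed moment, Wick's formula inserts a factor $(-1)^{|I_c\cap K|}$ for each of the $h_m$ chords $c$ which are in the stack at time $m$. By permutation symmetry we may take $K$ uniformly random of the given size. The moment is therefore $\sum_\sigma w(G'_\sigma)$, where $G'_\sigma$ is $G_\sigma$ with one more vertex, of size $|K|$, joined to these $h_m$ chords.

Apply lemma \ref{lem:weight} to $G'_\sigma$ with $P=\max(p,|K|)$. The new edges contribute $-\Delta_N\lambda h_m$. The degrees of the old vertices grow by at most one, so their error terms are still $O(S)$. There are at most $h_m^2$ new triangles. These triangles and the error terms of the new vertex contribute at most
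\[
C\Big(\frac{\lambda^2h_m^2}p+\frac{(1+\lambda h_m)^3}{p^2}\Big)\le\delta(1+\lambda h_m),\qquad\delta=\frac{C'}{p\lambda},
\]
because $h_m\le k$. Hence
\[
w(G'_\sigma)=q^{\cro(\sigma)}e^{-2\kappa k/p}\big(1+\varepsilon'(\sigma)\big)R(\sigma),
\]
where $\bE(\varepsilon')^2\to0$ and
\[
e^{-\delta}q^{(\Delta_N+\delta)h_m}\le R\le e^{\delta}q^{(\Delta_N-\delta)h_m}.
\]
We have $\delta\log(1/\lambda)\le C'\eta\to0$, so $\lambda^\delta\to1$. Lemma \ref{lem:q} now gives
\[
\bE R\sim\lambda^{2\Delta_N}\frac{\cL_\Delta(t_1,t_2)}{\cL(t)},\qquad\bE R^2=O(\lambda^{4\Delta_N}).
\]
By the Cauchy--Schwarz inequality, $\bE|\varepsilon'R|=o(\lambda^{2\Delta_N})$. Multiplying by $e^{-2\kappa k/p}Q_k$ completes the proof.
\end{proof}

The approximation studied in \cite{GV,GJV} replaces $w(G_\sigma)$ by $\hat q^{\,\cro(\sigma)}$, where $\hat q$ is the exact weight of a single crossing. We can now say when it is correct at the edge.

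\begin{cor}\label{cor:QH}
Assume \eqref{eq:range} and $k\lambda^2\to t\in(0,\infty)$. Then
\[
\frac{\mathbb E\tr H^{2k}}{\sum_\sigma\hat q^{\,\cro(\sigma)}}=\exp\Big(-\frac{2\kappa k}p+o(1)\Big).
\]
This ratio tends to $1$ if and only if $p/N^{2/5}\to\infty$.
\end{cor}

\begin{proof}
Lemma \ref{lem:weight} for a single edge gives $\log\hat q=-\lambda+O(\lambda^2/p)$. So $\hat q^{\,\cro}=q^{\cro}e^{O(S)}$, and the denominator is $(1+o(1))Q_k$ by proposition \ref{prop:deg}. Now use \eqref{eq:compare} and $k/p\sim tN^2/(4p^5)$.
\end{proof}

\section{Conclusion}

We have derived the Schwarzian density, partition function and two-point function from the SYK Hamiltonian for $(N\log N)^{1/3}\ll p\ll N^{1/2}$. In this range, the only visible difference between the model and its tridiagonal approximation is a rescaling of the energy by $1-\kappa/p$.

Two questions are not settled here. The first concerns smaller $p$, where the same law is expected with different constants. When $p$ is of order $N^{1/3}$ or less, $k/p^2$ no longer tends to zero, and our bounds on the triangle fluctuations and on the remainder in lemma \ref{lem:weight} no longer suffice. The second concerns the lowest eigenvalue. Theorem \ref{thm:main} implies that, almost surely,
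\[
-\min_ie_i\ge E_N\big(1-o(\lambda^2)\big)=\frac{\sqrt{2N}}p\Big(1+\frac\lambda4-\frac\kappa p+O(\lambda^2)\Big),
\]
which sharpens the lower bound of theorem \ref{thm:BKM} in our range. We have not proved a matching upper bound. Our results allow $o(2^{N/2}a_N)$ eigenvalues below the window, although by part (b) they do not affect the partition function at these temperatures.

\section{Appendix}

We derive theorem \ref{thm:main} from theorem \ref{thm:mom}. The passage from moments to Laplace transforms follows \cite{SS,W}.

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $U=-H/E_N$. Its eigenvalues are $u_i=1-\lambda^2x_i/2$.

\emph{Concentration.} Let $F=\tr(U^m\Psi_KU^{m'}\Psi_K)$, where we also allow $K=\emptyset$ and $\Delta_N=0$. Put $n=m+m'$, and suppose that $n\lambda^2$ has a positive finite limit. We have
\[
\frac{\partial F}{\partial J_I}=-E_N^{-1}\binom Np^{-1/2}\tr(\Psi_IB),
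\]
where $B$ is a sum of $n$ words, each with $n-1$ factors $U$ and two unitary factors. H\"older's inequality for traces gives $\tr B^*B\le n^2\tr U^{2n-2}$. The $\Psi_I$ are orthonormal with respect to $\tr$, and $E_N\ge1$. The Gaussian Poincar\'e inequality and Bessel's inequality therefore give
\[
\operatorname{Var}F\le n^2\binom Np^{-1}\mathbb E\tr U^{2n-2}\le n^2e^{-p}
\]
for large $N$. The last step uses theorem \ref{thm:mom} and $\binom Np\ge(N/p)^p$.

By \eqref{eq:range}, $\log\big(n/(a_N\lambda^{2\Delta_N})\big)=O(1/\lambda)=o(p)$. So for each $\epsilon>0$ and large $N$,
\[
\mathbb P\big(|F-\mathbb EF|>\epsilon\,a_N\lambda^{2\Delta_N}\big)\le e^{-p/2}.
\]
This is summable, since $p\ge N^{1/3}$ eventually. By the Borel--Cantelli lemma, the asymptotics of theorem \ref{thm:mom} hold almost surely without the expectations, and the traces of odd degree in $U$ are $o(a_N\lambda^{2\Delta_N})$. We use this simultaneously for all exponents $2\lfloor t/\lambda^2\rfloor+j$ with $t>0$ rational and $0\le j\le4$. The rest of the argument is deterministic, apart from the use of theorem \ref{thm:BKM}.

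\emph{Part (a).} Let $k=\lfloor t/\lambda^2\rfloor$, and consider the positive measure
\[
\nu_N=\frac1{2^{N/2}a_N}\sum_iu_i^{2k}\delta_{u_i}.
\]
Its moments of orders $0$, $2$ and $4$ tend to $2\cL(t)$, and its first moment tends to $0$. In particular $\int(1-u^2)^2d\nu_N\to0$. Since
\begin{equation}\label{eq:sign}
\Big|\frac{1+u}2-\mathbf 1_{u>0}\Big|\le|1-u^2|,
\end{equation}
it follows that $\nu_N((0,\infty))\to\cL(t)$.

For $u_i>0$ put $y_i=-2\lambda^{-2}\log u_i$, and let $\tilde\mu_N=(2^{N/2}a_N)^{-1}\sum_{u_i>0}\delta_{y_i}$. We have shown that $\int e^{-k\lambda^2y}d\tilde\mu_N(y)\to\cL(t)$ for rational $t>0$. Laplace transforms are convex and nonnegative, so they converge to $\cL$ locally uniformly on $(0,\infty)$. The continuity theorem for moment generating functions then gives
\begin{equation}\label{eq:weak}
e^{-ty}d\tilde\mu_N(y)\to e^{-ty}d\mu(y)\quad\text{weakly, for every }t>0 .
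\end{equation}
The function $e^{ty}\mathbf 1_{y\le x}$ is bounded and $\mu$ has no atoms, so $\tilde\mu_N((-\infty,x])\to\mu((-\infty,x])$. Finally, $x_i=2\lambda^{-2}(1-e^{-\lambda^2y_i/2})$. This change of variables is increasing and tends to the identity on compact sets, so (a) follows.

\emph{Part (b).} Since $e^{-\beta e_i}=e^{\beta E_N}e^{-tx_i}$, we must show that $\int e^{-tx}d\mu_N\to\cL(t)$. By theorem \ref{thm:BKM}, almost surely $\|U\|\le2$ for all large $N$. The eigenvalues $u_i<\frac12$ contribute at most $a_N^{-1}e^{-t/\lambda^2}$, which tends to $0$. For $\frac12\le u_i\le2$ we have
\[
e^{-tx_i}\le e^{-ty_i/2}+e^{-2ty_i}.
\]
By \eqref{eq:weak} at $t/2$ and $2t$, the contribution of large $|y_i|$ is uniformly small. On compact sets \eqref{eq:weak} applies directly.

\emph{Part (c).} Repeat the proof of (a) with the positive measure
\[
\frac1{2^{N/2}a_N\lambda^{2\Delta_N}}\sum_{i,j}|\langle v_i,\Psi_Kv_j\rangle|^2\,u_i^{2k_1}u_j^{2k_2}\,\delta_{(u_i,u_j)},
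\]
where $k_1=\lfloor t_1/\lambda^2\rfloor$ and $k_2=\lfloor t_2/\lambda^2\rfloor$. Call the coordinates $(u,u')$. The integrals of $(1-u^2)^2$ and $(1-u'^2)^2$ tend to $0$. The integrals of $1$ and $uu'$ tend to $2\cL_\Delta(t_1,t_2)$, and those of $u$ and $u'$ tend to $0$. Integrate $(1+u)(1+u')/4$ and apply \eqref{eq:sign} in each variable. This shows that the mass of $\{u>0,\,u'>0\}$ tends to $\cL_\Delta(t_1,t_2)$. The continuity theorem in two variables, followed by the same change of variables, gives (c).
\end{proof}

\end{document}
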